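# CUTOFF FOR THE OVERLAPPING-CYCLES SHUFFLE

Claude

*Autonomous unpublished manuscript*

In the overlapping-cycles shuffle, a fair coin decides whether the $n$th or the $(n-k)$th card goes to the top of a deck of $n$ cards. We prove that the whole deck has a cutoff, uniformly in $1\le k\le n-2$, and we find its limit profile. The cutoff occurs at time $\frac12\tau\log n$ with a window of order $\tau$, where $1/\tau$ is the squared length of the shortest nonzero vector of an explicit planar lattice. When $k/n$ stays away from $1$, the time $\tau$ has the order of the relaxation time of one card. For $k$ near $n$ it can be larger by a factor of order $n$. This settles a question of Angel, Peres and Wilson.

## 1. Introduction.

Put $m=n-k$. At each step of the overlapping-cycles shuffle we toss a fair coin, and move the $n$th card to the top on heads and the $m$th card on tails. The shuffle was introduced by Jonasson [7]. Angel, Peres and Wilson [1] found the asymptotics of the relaxation time $t_{\rm rel}$ of a single card, which depends on the rational approximations of $k/n$. They asked whether the whole deck mixes in time $O(t_{\rm rel}\log n)$.

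For $k=1$, the Rudvalis shuffle, Hildebrand [3] and Wilson [13] showed that the mixing time has order $n^3\log n$, and Jiang [6] recently obtained the cutoff and its profile. Wilson also proved a lower bound of $(1-o(1))n^3\log n/(2\pi^2)$ for the shift-or-swap shuffle, which is the case $m=2$. Jonasson [8] gave upper bounds for variants with $m=\lfloor n/2\rfloor$. For $k/n$ bounded away from $0$ and $1$, Blumberg, Morris and Oberschelp [2] determined the mixing time within a factor of $\log^3n$. Their bounds are $O(n^2\log^3n)$ at rationals and $O(n^{3/2}\log^3n)$ at the inverse golden ratio.

Here we determine the distance to equilibrium of the whole deck, up to $o(1)$, for every $k\le n-2$. When $k=n-1$ the deck is only rotated and never mixes.

1.1. *Heuristics.* A slow mode of one card assigns a phase to each position. At each step the phase advances by a fixed angle $\theta$, plus or minus an amount which is $0$ above position $m$, some small $\beta$ at $m$, and $\theta$ below $m$. The mode therefore decays at rate $(\beta^2+k\theta^2)/(2n)$. This is the expression minimized in [1].

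However, all the cards see the same coin. The average $(\beta+k\theta)/n$ of the three amounts turns all the phases together, and this does nothing to destroy their alignment. For the deck, the mean square should therefore be replaced by the variance. The common rotation should survive only as a random phase in the limit profile.

1.2. *Statement of results.* Let $g_t\in S_n$ be the permutation produced by $t$ steps. If $k$ is odd, let $U_t$ be uniform on $S_n$. If $k$ is even, the sign of $g_t$ is deterministic, and we let $U_t$ be uniform on the permutations of that sign. Put
$$d(t)=\|\operatorname{Law}(g_t)-U_t\|_{\rm TV},\qquad t_{\rm mix}(\epsilon)=\min\{t:d(t)\le\epsilon\}.$$
Throughout, $1\le k\le n-2$, and $\epsilon\in(0,1)$ is fixed.

**THEOREM 1.** *Let $k$ be the integer nearest to $pn/q$, where $p/q\in(0,1)$ is a fixed reduced fraction. Let $A=1$ if $p\equiv q \pmod 2$ and $A=2$ otherwise. For every real $s$,*
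$$d\Big(\Big\lfloor\frac{n^2(\log n+2s)}{\pi^2A^2p(q-p)}\Big\rfloor\Big)\to\frac12\int_0^\infty\big|e^{-e^{-2s}}I_0(2e^{-s}\sqrt x)-1\big|\,e^{-x}\,dx,$$
*where $I_0$ is the modified Bessel function.*

The next theorem answers the question of [1]. The answer is yes when $k/n$ is bounded away from $1$, and no in general.

**THEOREM 2.**

(i) *For all $k$, we have $\frac12-o(1)\le \dfrac{t_{\rm mix}(\epsilon)}{t_{\rm rel}\log n}\le\big(\frac12+o(1)\big)\dfrac n{m-1}$.*

(ii) *If $k=o(n^{2/3})$, then $t_{\rm mix}(\epsilon)\sim n^3\log n/(4\pi^2k(k+1))$.*

(iii) *If $m=o(n^{2/3})$, then $t_{\rm mix}(\epsilon)\sim n^3\log n/(\pi^2m(m-1))$. If $m=o(\sqrt n)$, the ratio in* (i) *is asymptotic to $n/(2m(m-1))$, which tends to infinity.*

To describe the general case, define
$$\Lambda=\{(\theta,\beta):\theta\in\tfrac\pi n\mathbb Z,\ \beta\equiv m\theta \bmod 2\pi\},\qquad \mu(\theta,\beta)=\frac{\beta+k\theta}n,$$
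$$Q(\theta,\beta)=\frac{(m-1)\beta^2+k(\beta-\theta)^2+k(m-1)\theta^2}{2n^2},\qquad \frac1\tau=\min_{\lambda\in\Lambda\setminus0}Q(\lambda).\tag{1}$$

**THEOREM 3.** *Uniformly in $k$, we have $t_{\rm mix}(\epsilon)=\frac12\tau\log n+O_\epsilon(\tau)$.*

All three theorems follow from our main result. Let $\Lambda^+$ contain one point from each pair $\pm\lambda\in\Lambda$ with $0<Q(\lambda)\le2/\tau$. It has at most nine elements. Let $Z_\lambda$, $\lambda\in\Lambda^+$, be standard complex Gaussians, with $\mathbb E|Z_\lambda|^2=1$, and let $\xi$ be a standard real Gaussian, all independent.

**THEOREM 4.** *Fix $s\in\mathbb R$. Let $t=\lfloor\tau(\frac12\log n+s)\rfloor$ and $\alpha_\lambda=\sqrt n\,e^{-Q(\lambda)t}$. Then, uniformly in $k$,*
$$d(t)=\Big\|\operatorname{Law}\big(Z_\lambda+\alpha_\lambda e^{i\mu(\lambda)\sqrt t\,\xi}\big)_{\lambda\in\Lambda^+}-\operatorname{Law}(Z_\lambda)_{\lambda\in\Lambda^+}\Big\|_{\rm TV}+o(1).$$

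PROOF OF THEOREM 3. We have $\max\alpha_\lambda=e^{-s}+o(1)$. So the distance in Theorem 4 is $O(e^{-s})$. Comparing the moduli of the coordinate with the largest shift shows that it tends to $1$ as $s\to-\infty$. □

PROOF OF THEOREM 1. There is a lattice point with $\theta=\pi Aq/n$ and $\beta=O(1/n)$, and there $Q=\pi^2A^2p(q-p)/(2n^2)+O(n^{-3})$. Any point with $Q=O(n^{-2})$ has $\theta=O(1/n)$ and $\beta=o(1)$, so it is a multiple of this one. Thus $\Lambda^+$ is a single point. Since $\mu^2t\asymp\log n$, the random phase becomes uniform. Averaging the Gaussian likelihood ratio over this phase gives $e^{-\alpha^2}I_0(2\alpha|Z|)$, and $|Z|^2$ is exponential. □

PROOF OF THEOREM 2. Put $Q_1=(\beta^2+k\theta^2)/(2n)$. Theorem 4 of [1] states that $1/t_{\rm rel}\sim\min_{\Lambda\setminus0}Q_1$, uniformly in $k$. We have $Q=Q_1-\mu^2/2$, so Cauchy–Schwarz gives $\frac{m-1}nQ_1\le Q\le Q_1$. This proves (i).

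At the primitive points $\frac{2\pi}n(1,-k)$ and $\frac\pi n(1,m)$, the form $Q$ equals $2\pi^2k(k+1)/n^3$ and $\pi^2m(m-1)/(2n^3)$, respectively. The lattice has covolume $2\pi^2/n$, and $\det Q=k(m-1)/(4n^3)$. Hence linearly independent points satisfy $Q(\lambda)Q(\lambda')\ge\pi^4k(m-1)/n^5$. It follows that, up to sign, $\Lambda^+$ consists of the first point in case (ii) and of the second in case (iii). Finally, $\min Q_1\sim\pi^2/(2n^2)$ when $m=o(\sqrt n)$. □

In case (ii) we have $\mu=0$, so the profile is $\operatorname{erf}(e^{-s}/2)$. For $k=1$ this is the total variation profile of [6].

REMARK. Hermite's inequality says that the minimum of a positive binary form on the nonzero points of a lattice is at most $2/\sqrt3$ times the covolume times the square root of the determinant. Applied to $Q_1$, it gives $1/t_{\rm rel}\le(2\pi^2/\sqrt3+o(1))k^{1/2}n^{-2}$. This is the inequality asked for in the second open problem of [1].

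REMARK. Several of our tools come from earlier work. The collisions, the time reversal and a version of the coordinate $\psi$ below appear in [2]. Wilson [13] obtained his lower bounds by keeping track of a common rotation. The study of one card given the paths of others goes back to Morris [9] and to Hoang, Morris and Rogaway [4]. Our use of a random list of cards, and the passage from complements of blocks to Fourier bounds in Section 5, follow the recent analysis of the Thorp shuffle [10]. In that argument the passage costs a constant factor in time. Lemma 12 reduces the cost here to an additive $O(\tau)$.

ROADMAP. Section 2 introduces the phases. Section 3 proves two estimates for a pair of cards. Section 4 uses them to find the law of one card given the paths of almost all the others. Section 5 treats the remaining cards and proves Theorem 4.

## 2. Phases of a single card.

We take $n$ large. The letters $c,C$ denote positive constants, independent of $n$ and $k$, which may change from line to line. An event has *overwhelming probability* if its complement has probability smaller than every power of $1/n$. Norms of functions of positions use counting measure, and $\|\cdot\|$ is the $\ell^2$ norm. Cards are named by their initial positions, and $(gw)(gx)=w(x)$. The *top* of the deck is $[1,m]$ and the *bottom* is $[m+1,n]$.

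The reflection $x\mapsto m+1-x \pmod n$ conjugates each move to its inverse. So the time reversal of the shuffle is the same shuffle with relabeled positions.

Let $\sigma=\lceil\sqrt{\min(k,m-1)}\,\rceil$ and $\Lambda_L=\{\lambda\in\Lambda:Q(\lambda)\le L/\tau\}$ for $L\ge1$. From (1), Hermite's inequality and the packing of discs, respectively, we get
$$nQ(\theta,\beta)\asymp\beta^2+\sigma^2\theta^2,\qquad \tau\ge cn^{3/2},\qquad|\Lambda_L|\le9L.\tag{2}$$
Consequently $\tau\le Cn^3$, and
$$|\theta|+|\beta|\le C\sqrt L\,n^{-1/4}\ \text{ on }\Lambda_L,\qquad \sum_{\lambda\ne0}e^{-2Q(\lambda)t}\le Ce^{-2t/\tau}\ \text{ for }t\ge\tau.\tag{3}$$

Put $\psi(x)=x$ in the top and $\psi(x)=2x-1$ in the bottom. Let $\varepsilon_j=1$ if toss $j$ is heads, and $\varepsilon_j=-1$ otherwise. Modulo $2n$, step $j$ increases $\psi$ by $1$, by $1+m\varepsilon_j$ or by $1+\varepsilon_j$, according as the card is above, at or below position $m$.

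For $\lambda=(\theta,\beta)$ let $f_\lambda=e^{i\theta\psi}$. Let $H$ take the values $0,\beta,\theta$ in these three cases, and put $G=H-\mu(\lambda)$. Then $\sum G=0$, $\|G\|^2=2nQ(\lambda)$, and
$$f_\lambda(g_tx)=f_\lambda(x)\,e^{i\phi_t}\,\Theta_t(x),\tag{4}$$
where
$$\phi_t=\theta t+\mu\sum_{j\le t}\varepsilon_j,\qquad\Theta_t(x)=\exp\Big(i\sum_{j\le t}\varepsilon_jG(g_{j-1}x)\Big).$$
We often omit $\lambda$ from the notation. The sum in $\Theta_t$ is a martingale, so for a uniformly chosen $x$,
$$\mathbb E|\Theta_t(x)-1|^2\le2Qt.\tag{5}$$

Define a two-to-one map $\rho:\mathbb Z/2n\to[1,n]$ by $\rho^{-1}(x)=\{x,x+m\}$ in the top and $\rho^{-1}(x)=\{2x-1,2x\}$ in the bottom. Put
$$\hat w(\theta)=\frac1{2\sqrt n}\sum_{y=1}^{2n}w(\rho y)e^{i\theta y},\qquad\theta\in\tfrac\pi n\mathbb Z/2\pi\mathbb Z.$$
This transform is an isometry. For functions of two positions we apply it in each variable. When $L\le n^{1/8}$, the points of $\Lambda_L$ have distinct frequencies $\theta$. We then write $\hat w(\lambda)=\hat w(\theta)$ and $\|w\|_L^2=\sum_{\Lambda_L}|\hat w(\lambda)|^2$. We have $|\hat w|\le\|w\|_1/\sqrt n$ and
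$$\sqrt n\,\hat w(\lambda)=\sum_xw(x)f_\lambda(x)+O\big((|\theta|+|\beta|)\|w\|_1\big).\tag{6}$$
Taking $w=1$ shows that $f_\lambda$ has mean $O(|\theta|+|\beta|)$ for $\lambda\in\Lambda_L\setminus0$.

## 3. Estimates for two cards.

Let $P$ be the transition matrix of two cards, on ordered pairs of distinct positions. It is doubly stochastic. Call two positions $x,x'$ *close* if $\psi(x)-\psi(x')\equiv jm+d\pmod{2n}$ for integers $|j|\le5$ and $|d|\le5\sigma$.

**LEMMA 5.** *There is an even $T_1\asymp n$ such that, whenever the pairs $x,x'$ are close in each coordinate,*
$$\|P^{T_1}(x,\cdot)-P^{T_1}(x',\cdot)\|_{\rm TV}\le1-c.$$

PROOF. We couple two copies of the chain so that they meet by time $Cn$ with probability at least $c$.

A toss made while one of the two cards is at $m$ is a *decision*. Heads *admits* the card to the bottom and tails *refuses* it. In a *steered* chain we choose the decisions, and the other tosses remain fair. A path with $O(1)$ decisions has true probability at least $c$ times its steered probability. We may therefore steer both copies, provided we use $O(1)$ decisions. We also use the local estimate $\binom Nj2^{-N}\asymp(N+1)^{-1/2}$, valid when $0\le j\le N$ and $j=N/2+O(\sqrt{N+1})$. Let $\delta$ be a small absolute constant, to be fixed in Case 2.

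*Case 1: $m\ge\delta n$.* Here $\sigma\asymp\sqrt k$, and $O(n)$ steps contain $O(1)$ decisions. A card at position $y$ in the top at time $t$ has *slot* $y-t \bmod m$. Refusing a card preserves its slot.

First refuse both cards until time $3n$. A card starting at $y>m$ reaches position $1$ at time $2(n-y+1)+O(\sigma)$ with probability at least $0.9$, and then its slot is $\psi(y)-2n+O(\sigma)$. Recall that $2n\equiv2k\pmod m$. So with probability at least $c$, the slots of card $i$ in the two copies now differ by $2kj_i+O(\sigma)$, for bounded integers $j_1,j_2$.

In an *excursion* we admit one card once and always refuse the other. If the admitted card spends $\nu$ steps in the bottom, its slot decreases by $\nu$. Suppose that $2k\le\nu\le2k+C\sigma$ and that the resulting slot is not that of the other card. Then the last of the $\nu$ tosses is not a decision. If $e$ of them are decisions, this value of $\nu$ has probability
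$$\binom{\nu-e-1}{k-1}2^{-(\nu-e)}\ge c/\sigma.$$
Here $e=O(1)$, and $e\le1$ when $k$ is bounded, so that always $\nu-e\ge k$.

Make $|j_i|$ excursions of card $i$ in the appropriate copy. With probability at least $c$, this reduces both slot differences to $O(\sigma)$. Now make one excursion of card 1 in each copy. For large $C$, at least $\sigma$ slots have probability at least $c/\sigma$ in both copies, so we can match the slots with probability $c$. Do the same for card 2, and refuse both cards from then on. The copies now agree.

*Case 2: $m<\delta n$.* Here $\sigma\asymp\sqrt m$, and we measure time by the number of heads. The *slot* of a card in the bottom is the index, modulo $k$, of the head that will move it to position $1$. A passage through the top containing $\nu$ heads, including the admitting head, adds $\nu$ to the slot. A card starting at $y>m$ has slot $n+1-y$. A card starting in the top is given slot $0$, and its initial stay counts as a passage.

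In what follows, the slots of card $i$ in both copies stay within $Cm$ of one value, with $C$ independent of $\delta$. For small $\delta$ we can thus choose $s_0\in[k,2k)$ at distance at least $k/10$, modulo $k$, from every slot that occurs. We use three rounds, ending at heads number $s_0$, $s_0+k$ and $s_0+2k$. At these moments all the cards are in the bottom. Each card makes exactly one passage in each of the last two rounds.

In the first round we always admit. There are $O(1)$ passages, each with $\nu\le m$. By closeness, and since $n\equiv m\pmod k$, the two slots of each card end within $(B-1)m$ of each other, for an absolute integer $B$.

The second round separates the cards. Admit card 1 at once. If the slots of the two cards in the first copy are at least $10Bm$ apart, admit card 2 at once. Otherwise, in both copies, refuse card 2 until its passage contains at least $20Bm$ heads, so that $20Bm\le\nu\le20Bm+m$. After this round the two slots of each card are within $Bm$ of each other, and in each copy the two cards are at least $7Bm$ apart.

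The tosses that are not decisions are fair, and a decision for card 1 is a head. So Kolmogorov's inequality shows that the following holds with probability at least $c$. The two rounds use $O(1)$ decisions, every complete passage has $\nu\in\frac m2\mathbb Z+O(\sigma)$, and an initial passage from $y$ has $\nu=(m-y)/2+O(\sigma)$. On this event, closeness implies that the slot difference $\Delta$ of each card lies in $\frac m2\mathbb Z+O(\sigma)$.

In the third round, consider one card, and order the copies so that the first is ahead by $\Delta\in[0,Bm]$. Admit the card at its second decision in the first copy. Admit it at decision $j$ in the second copy, where $j-2$ is an integer nearest to $2\Delta/m$. A passage then contains at most $5Bm$ heads, so the two cards pass separately and independently. The new slots agree if
$$\Delta+\operatorname{Bin}(2(m-1),\tfrac12)=\operatorname{Bin}(j(m-1),\tfrac12).$$
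The means differ by $O(\sigma)$, the variances have order $\sigma^2$, and both supports contain $\Delta$. So we can match both cards with probability $c$.

Hence in the true chains too, the positions at head number $s_0+2k$ can be made to agree with probability $c$, with both cards at least $k/10$ heads from leaving the bottom. By Chebyshev's inequality, at a cost of $c/2$ we may require that both copies reach this head at time $2(s_0+2k)+O(\sqrt n)$. The next $\lfloor k/20\rfloor$ heads move the cards deterministically. They take a negative binomial time with standard deviation of order $\sqrt n$. With probability $c$ we can couple these two times so as to cancel the discrepancy. □

Extend a function $F$ of distinct pairs to the diagonal by $F^e(x,x)=F(x,x+1)$, with addition modulo $n$. Let $R_L(F)$ be the $\ell^2$ norm of $\widehat{F^e}$ on the frequencies outside $\Lambda_L\times\Lambda_L$.

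**LEMMA 6.** *For $1\le L\le n^{1/8}$,*
$$R_L(P^{T_1}F)^2\le\frac{C\tau}{nL}\big(\|F\|^2-\|P^{T_1}F\|^2\big).\tag{7}$$
*Moreover, every entry of $P^t$ is at most $CL^2/n^2$ when $t\ge C(\tau/L)\log n$.*

PROOF. Put $u=P^{T_1}F$, and let $v(x)$ be the variance of $F$ under $P^{T_1}(x,\cdot)$. Then $\sum v=\|F\|^2-\|u\|^2$. For close pairs, integrating over the common part of the two laws in Lemma 5 gives $|u(x)-u(x')|^2\le C(v(x)+v(x'))$.

Pull $u^e$ back to $(\mathbb Z/2n)^2$ by $\rho$. Each pair is represented at most eight times. A shift of one coordinate by $m$, or by $d\in[1,\sigma]$, leads to a close pair. So each such shift changes the pullback by at most $C\sum v$ in squared norm. For a lattice point $(\theta,\beta)\in(-\pi,\pi]^2$ outside $\Lambda_L$, (2) gives
$$|e^{im\theta}-1|^2+\frac1\sigma\sum_{d=1}^\sigma|e^{id\theta}-1|^2\ge c\big(\beta^2+\min(1,\sigma^2\theta^2)\big)\ge\frac{cnL}\tau.$$
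Parseval's identity now gives (7).

If $\|F\|_1\le1$, the frequencies in $\Lambda_L^2$ contribute at most $CL^2/n^2$ to $\|u^e\|^2$. So (7) yields
$$(1+cnL/\tau)(\|u\|^2-CL^2/n^2)\le\|F\|^2-CL^2/n^2.$$
Iterating from a point mass, the columns of $P^t$ have squared norm at most $CL^2/n^2$ once $t\ge C(\tau/L)\log n$. By time reversal so do the rows. Apply Cauchy–Schwarz to $P^{2t}$. □

From now on we fix
$$D=\log^2n,\qquad M=\log^{10}n,\qquad L=M^{15}.$$
The next lemma says that the low frequencies evolve almost deterministically, apart from the common rotation.

**LEMMA 7.** *For $\lambda\in\Lambda_L$, $t\le\tau\log n$ and any $w$,*
$$\mathbb E\big|\widehat{g_tw}(\lambda)-e^{i\phi_t-Qt}\hat w(\lambda)\big|^2\le n^{-c}\|w\|^2.$$

PROOF. Let $(X_j,X_j')$ be the stationary two-card chain. We first show that
$$\mathbb E\Big|\sum_{j<t}G(X_j)^2-2Qt\Big|\le n^{-c},\qquad\mathbb E\Big|\sum_{j<t}G(X_j)G(X'_j)\Big|\le n^{-c}.\tag{8}$$

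Let $F_0=G^2-2Q$, and let $u(x)$ be the expected sum of $F_0$ along the path from $x$ before it first reaches $m$. This path spends expected time at most 2 at each site, so $\|u\|_\infty\le2\|F_0\|_1\le8nQ$. Since $\sum F_0=0$, we have $u-P_1u=F_0$, where $P_1$ is the one-card matrix. Thus $\sum_{j<t}F_0(X_j)$ is $O(nQ)$ plus a martingale. Its increments have mean square
$$(\|u\|^2-\|P_1u\|^2)/n\le2\|u\|_\infty\|F_0\|_1/n=O(nQ^2).$$
The first bound in (8) follows from $Q\le L/\tau$ and $\tau\ge cn^{3/2}$.

For the second bound put $L'=n^{1/8}$. For $\lambda'=(\theta',\beta')\in\Lambda_{L'}\setminus0$, summing a geometric series gives
$$\Big|\sum_{y=2m+1}^{2n}e^{i\theta'y}\Big|\le C\min(\sigma^2,n|\beta'|)\le C\sigma\sqrt{n|\beta'|}.$$
Hence
$$|\hat G(\lambda')|^2=|\hat H(\lambda')|^2\le C(\beta^2/n+\sigma^2\theta^2|\beta'|)\le CnQ\,n^{-3/16}.$$
Also $\hat G(0)=0$. Let $F(x,y)=G(x)G(y)$ for $x\ne y$, so that $\|F\|\le2nQ$. Deleting the diagonal from $G\otimes G$ changes each Fourier coefficient by at most $2Q$. So the extension of $F$ by zero has Fourier norm at most $CnQn^{-1/16}$ on $\Lambda_{L'}^2$. Therefore
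$$|\langle F,P^jF\rangle|\le C(nQ)^2n^{-1/16}+2nQ\,R_{L'}(P^jF).$$
Summing (7) gives $\sum_{j\ge T_1}R_{L'}(P^jF)^2\le C(\tau/L')\|F\|^2$. We bound the terms with $j<T_1$ trivially and use Cauchy–Schwarz on the others. This gives
$$\mathbb E\Big(\sum_{j<t}F(X_j,X_j')\Big)^2\le\frac{2t}{n(n-1)}\sum_{j<t}|\langle F,P^jF\rangle|\le CL^2n^{-1/16}\log^2n,$$
which completes (8).

Next let $a_j$ be predictable with $|a_j|\le1$, and put $\Gamma=-\sum_{j\le t}\log\cos a_j$. For every $v\ge0$,
$$\big|\mathbb Ee^{i\sum\varepsilon_ja_j}-e^{-v}\big|\le C\,\mathbb E|\Gamma-v|.\tag{9}$$
To see this, stop the martingale $e^{-v}\prod_j(e^{i\varepsilon_ja_j}/\cos a_j)$ just before the partial sums of $\Gamma$ exceed $v+1$. Its final value differs from $e^{i\sum\varepsilon_ja_j}$ by at most $C|\Gamma-v|$.

Apply (9) to $a_j=G(g_{j-1}x)$ with $v=Qt$, and to $a_j=G(g_{j-1}x)-G(g_{j-1}y)$ with $v=2Qt$. By (3) and (8), the bounded kernel
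$$\mathbb E\big[(\Theta_t(x)-e^{-Qt})\overline{(\Theta_t(y)-e^{-Qt})}\big]$$
has average modulus at most $n^{-c}$. Its Hilbert–Schmidt norm is therefore at most $n^{1-c}$. The lemma follows from (4) and (6). □

## 4. One card given the paths of others.

Group the steps in consecutive pairs. From now on all times are even. The outcomes heads–tails and tails–heads differ by a 3-cycle of the cards at positions $m-1,m,n$. We call either outcome a *collision* of these three cards.

In any $6n$ steps, from any starting position, the number of collisions of a given card has mean at least $c$ and a uniform exponential tail. For the mean, note that the card reaches $m-1$ in expected time at most $2n$. It is at $m$ one step later, and one of these two times is even. For the tail, note that after a visit to $m$ or to $n$, the card has probability at least $\frac12$ of needing $n$ or more steps to return there. In particular, with overwhelming probability no card has more than $D$ collisions in $6n$ given steps.

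Let $V$ be a set of cards and put $V_t=g_tV$. A collision is *hidden* if its three cards all belong to $V$. The *$V$-record* lists the outcomes of the pairs of steps, except that it does not say which of the two outcomes occurred at a hidden collision. By induction, the record determines $V_t$ and the paths of all cards outside $V$. Given the record, the hidden outcomes are independent and fair. Shrinking $V$ refines the record. We write $\omega$ for the record when $V$ is the whole deck. It determines $\phi_t$ and the sign of $g_t$.

Let $K_t(x,y)$ be the conditional probability that $g_tx=y$, given the $V$-record. This is a doubly stochastic matrix from $V$ to $V_t$. For a real $w$ supported on $V$, put
$$w_t=\mathbb E[g_tw\mid V\text{-record}],\qquad\chi(w)=\sqrt{|V|}\,\|w\|\ge\|w\|_1.$$
Then $(V_t,w_t)$ is a Markov chain, along which $\|w_t\|$ and $\|w_t\|_1$ never increase. By Lemma 7 and the inequalities of Jensen and Markov, for each $T\le\tau\log n$ we have, with probability at least $1-n^{-c}$,
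$$\big|\hat w_T(\lambda)-e^{i\phi_T-QT}\hat w(\lambda)\big|\le n^{-c}\|w\|\quad\text{for all }\lambda\in\Lambda_L.\tag{10}$$

We first show that $w_t$ loses norm quickly unless it has substantial low frequencies.

**LEMMA 8.** *There are a time $T_*\le3\tau/M^3$ and a family of* regular *sets with the following properties. A uniform set of any given size at least $n/M$ is regular with overwhelming probability. If $V$ is regular, $u=|V|/n\ge1/M$, and $w$ is supported on $V$ with $\|w\|_L^2\le cu\|w\|^2$, then*
$$\mathbb E\|w_{T_*}\|^2\le\Big(1-\frac c{M^2D^2}\Big)\|w\|^2.$$

PROOF. For distinct cards, let $q(x,y,z)$ be the expected number of collisions of $\{x,y,z\}$ between times $T$ and $T+6n$. Set it to zero when two arguments agree. Put $q(x,y)=\sum_zq(x,y,z)$ and $q(x)=\sum_yq(x,y)$, so that $c\le q(x)\le C$.

The function $q(x,y)$ is obtained by applying $P^T$ to the corresponding function for $T=0$. When $T\ge\tau/M^3$, Lemma 6 gives $q(x,y)\le M^7/n$, and hence $\sum q(x,y)^2\le CM^7$. Sum (7) over the multiples of $T_1$ in $[\tau/M^3,2\tau/M^3]$. We find such a $T$ with $R_L(q)^2\le CM^{10}/L\le M^{-4}$. Fix it and put $T_*=T+6n$. The matrix $q^e$ has bounded operator norm, so splitting its Fourier transform gives
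$$|\langle w,qw\rangle|\le C\|w\|_L^2+2M^{-2}\|w\|^2.\tag{11}$$

Put $q_V(x,y)=\sum_{z\in V}q(x,y,z)$ and $q_V(x)=\sum_{y\in V}q_V(x,y)$. Call $V$ regular if
$$\max_x|q_V(x)-u^2q(x)|\le M^{-3},\qquad\|q_V-uq\|_{\rm op}\le M^{-3}.$$
Suppose that each point is put in $V$ independently with probability $u$. One point affects $q_V(x)$ by at most $2M^7/n$, so the bounded differences inequality gives the first condition with overwhelming probability. Each matrix $q(\cdot,\cdot,z)$ has norm at most $M^7/n$. The second condition thus follows from the matrix Hoeffding inequality [12]: a sum of $n$ independent centered symmetric $n\times n$ matrices, each of norm at most $r$, has norm above $a$ with probability at most $2n\exp(-a^2/(8nr^2))$. Conditioning on $|V|=un$ costs a factor of at most $n+1$.

For regular $V$ and $w$ as in the statement, (11) gives
$$\sum_{x,y,z\in V}q(x,y,z)(w(x)-w(y))^2=2\sum_xq_V(x)w(x)^2-2\langle w,q_Vw\rangle\ge cu^2\|w\|^2.\tag{12}$$

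Now reveal all the tosses before time $T$. By Jensen's inequality this can only increase $\mathbb E\|w_{T_*}\|^2$. Attach the value $w_t(g_tx)$ to card $x$. It equals $w(x)$ at time $T$. At the $j$th subsequent hidden collision, the three values are averaged with a cyclic shift of themselves. Let $d_j$ be the resulting loss of squared norm. Each value changes by at most $\sqrt{d_j}$, and just before the collision any two of the three differ by at most $2\sqrt{d_j}$. So for cards $x,y$ in collision $j$,
$$|w(x)-w(y)|\le2\sum_{j'\sim j}\sqrt{d_{j'}},$$
where $j'\sim j$ means that the two hidden collisions share a card. With overwhelming probability, each $j$ has at most $3D$ such neighbors. Square, sum over $j$ and take expectations. The left side of (12) is then at most $CD^2\,\mathbb E\sum d_j+n^{-1}\|w\|^2$, which proves the lemma. □

Put $T_2=2\lfloor\tau/\log n\rfloor$.

**LEMMA 9.** *Let $|V|\ge n/M$, let $w$ be supported on $V$ with sum zero, and let $T_2\le T\le\tau\log n$. Outside an event of probability $n^{-c}$, either some $V_t$ with $t\le T$ is not regular, or*
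$$\chi(w_T)^2\le Cn\sum_{\lambda\in\Lambda_L\setminus0}e^{-2Q(\lambda)(T-T_2)}|\hat w(\lambda)|^2+n^{-c}\chi(w)^2.\tag{13}$$

PROOF. Place $\lfloor cM^3/\log n\rfloor$ consecutive intervals of length $T_*$ in $[T-T_2,T]$. Consider the event that the hypotheses of Lemma 8 hold at the start of each of them. It contributes at most $\exp(-c\log^5n)\|w\|^2$ to $\mathbb E\|w_T\|^2$, so on this event (13) fails with negligible probability.

Off this event, if all the $V_t$ are regular, one of the starting times $t$ satisfies
$$\chi(w_T)^2\le\chi(w_t)^2\le Cn\|w_t\|_L^2.$$
Now apply (10) at all the starting times. □

**PROPOSITION 10.** *Let $V$ be a uniform set of a given size at least $n/M$. Let $w$ be supported on $V$, with sum zero and $\|w\|_1\le2$. Assume that $(V,w)$ is independent of the tosses, and write $\chi_t=\chi(w_t)$. There is an absolute integer $C_0$ such that:*

(i) $\mathbb P(\chi_t^2>CL)\le n^{-20}$ *for* $t\ge C_0T_2$;

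(ii) $\mathbb P(\chi_t>\frac12)\le n^{-20}$ *for* $t\ge C_0\tau$;

(iii) $\mathbb E(\chi_t^2-Ce^{-2t/\tau})_+\le n^{-c}e^{-2t/\tau}$ *for* $C_0\tau\le t\le\tau\log n$.

PROOF. Each $V_t$ is uniform, so with overwhelming probability all of them up to time $\tau\log n$ are regular. Let $c_1$ be the exponent in Lemma 9. Divide time into blocks, and say that a block *fails* if the exceptional event of that lemma occurs in it. Given the past, this has probability at most $n^{-c_1}$.

A successful block of length $T_2$ replaces $\chi^2$ by at most $CL+n^{-c_1}\chi^2$. By (3), a successful block of length $T\ge2\tau$ starting at time $t$ gives
$$\chi_{t+T}^2\le Ce^{-2T/\tau}\|w_t\|_1^2+n^{-c_1}\chi_t^2.\tag{14}$$
Initially $\chi^2\le4n$. Among $\lceil2/c_1\rceil+\lceil30/c_1\rceil$ blocks, at least $2/c_1$ succeed, except with probability $O(n^{-30})$. Blocks of length $T_2$ now give (i). Blocks whose length is a large constant times $\tau$ give (ii).

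Part (ii) implies (iii) when $t=O(\tau)$. For larger $t$, divide the time after $2\lceil C_0\tau\rceil$ into $O(1)$ blocks with lengths between $2\tau$ and $\frac14c_1\tau\log n$. By (14) and $\|w_t\|_1\le\chi_t$, a successful block multiplies $\chi^2$ by at most $Ce^{-2T/\tau}$. A failed block multiplies it by at most $1\le n^{c_1/2}e^{-2T/\tau}$. Since $j$ failures have probability $O(n^{-c_1j})$, (iii) follows. □

We can now identify the conditional law. For the rest of the paper $s$ is fixed, $t=\tau(\frac12\log n+s)+O(1)$ is even, and $C$ may depend on $s$. Let $\tilde f_\lambda$ be $f_\lambda$ minus its mean, and put
$$a_t(x,y)=\sum_{\lambda\in\Lambda_2\setminus0}e^{i\phi_t(\lambda)-Q(\lambda)t}\tilde f_\lambda(x)\overline{\tilde f_\lambda(y)}.$$
This kernel is real, is $O(n^{-1/2})$, has zero row and column sums, and is determined by $\omega$.

**LEMMA 11.** *Let $V$ be a uniform set of size $N\ge n/M$, let $x$ be uniform in $V$, and let $w=\delta_x-\mathbf 1_V/N$. Let $z_t$ be the restriction of $a_t(x,\cdot)/N$ to $V_t$, centered on $V_t$ to have sum zero. Then, uniformly in $N$,*
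$$\mathbb E\,\chi(w_t-z_t)^2=o(1/n).$$

PROOF. By Proposition 10(iii), $n\chi(w_t-z_t)^2$ is uniformly integrable, so it suffices to prove convergence in probability. All the estimates below hold with probability $1-o(1)$. By (6) and Chebyshev's inequality, the averages of the functions $f_\lambda$, $\lambda\in\Lambda_{4L}\setminus0$, over a uniform $N$-set are all $O(n^{-c})$.

Put $t_0=C_0T_2$ and $t'=t-T_2$. As $t_0=o(\tau)$, equations (4)–(6) give
$$\sqrt n\,\hat w_{t_0}(\lambda)=e^{i\phi_{t_0}}f_\lambda(x)+o(1)\qquad(\lambda\in\Lambda_2\setminus0).$$
Divide $[t_0,t']$ into $O(1)$ blocks of length at most $\frac c2\tau\log n$, with $c$ as in (10). At the start $t_j$ of each block, Proposition 10 gives $\|w_{t_j}\|\le C\sqrt{LM/n}\,e^{-t_j/\tau}$. Applying (10) to each block yields
$$\hat w_{t'}(\lambda)=e^{i(\phi_{t'}-\phi_{t_0})-Q(t'-t_0)}\hat w_{t_0}(\lambda)+O(n^{-1-c})\qquad(\lambda\in\Lambda_L\setminus0).$$
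So $\hat w_{t'}(\lambda)$ equals $n^{-1/2}e^{i\phi_{t'}-Qt'}f_\lambda(x)+o(1/n)$ on $\Lambda_2\setminus0$, and is $O(n^{-1-c})$ on $\Lambda_L\setminus\Lambda_2$.

The same is true of $\hat z_{t'}$, by (6), because $V_{t'}$ is uniform and $f_{\lambda'}\overline{f_\lambda}=f_{\lambda'-\lambda}$. Hence $\|w_{t'}-z_{t'}\|_L=o(1/n)$. Apply Lemma 9 to this difference over the last $T_2$ steps. It gives $\chi(w_t-z')=o(n^{-1/2})$, where $z'$ is the result of evolving $z_{t'}$ to time $t$.

Finally, let $g$ be the permutation made by these last steps. Since $T_2=o(\tau)$, (4) and (5) give $\mathbb E\chi(gz_{t'}-z_t)^2=o(1/n)$. The record determines $z_t$, so Jensen's inequality gives the same bound for $z'-z_t$. □

## 5. The whole deck.

The results of Section 4 apply until only $n/M$ cards remain unrevealed. We use representations of the symmetric group to show that these last cards carry no further information. The standard facts that we need can be found in [11].

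The *level* of the irreducible representation of $S_N$ with diagram $\nu$ is $r=N-\max(\nu_1,\nu_1')$, where $\nu_1$ and $\nu_1'$ are the lengths of the first row and column. Level zero consists of the trivial and sign representations. We use four properties.

(a) On restriction to a Young subgroup, the levels of the factors of any constituent sum to at most $r$. Indeed, by the Littlewood–Richardson rule their first rows sum to at least $\nu_1$, and their first columns to at least $\nu'_1$.

(b) On restriction to $S_{N-1}$ the level drops by 0 or 1. For large $N$, it drops on at most a fraction $3r/N$ of the dimension. To check this we may assume $r<N/3$ and $\nu_1=N-r$. Removing a box from the first row then preserves the level. By the hook formula, it accounts for a fraction at least $(\nu_1-\nu_2)/N\ge1-2r/N$.

(c) The squared dimensions of the representations of level at most $j$ sum to at most $2N^{2j}$. Indeed, up to a twist by the sign, each occurs in the action on $\lfloor j\rfloor$-tuples.

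(d) The average of all 3-cycles acts as a scalar at most $1-r/N$. Indeed, by the Jucys–Murphy formula, the sum of the $N(N-1)(N-2)/3$ three-cycles acts as the sum of the squared contents minus $\binom N2$. Summing along the arms and legs of the diagonal hooks bounds the sum of the squared contents by $(N-1)(N-r)(2N-1)/6$, with equality when $r=0$.

**LEMMA 12.** *Let $J=\lfloor n/100\rfloor$, and let $x_1,\dots,x_J$ be distinct random points. Suppose that the conditional law of each, given the past, is between $\frac12$ and $2$ times the uniform law on the unused points. Fix $\kappa$ disjoint triples of indices, let $\zeta_i$ be the 3-cycles on the corresponding points, and put $\mathcal A=\prod_i(1+\zeta_i)/2$. If $v$ is a vector of level $r$ in a unitary representation of $S_n$, then*
$$\mathbb E\|\mathcal Av\|^2\le2e^{-cr\kappa/n}\|v\|^2.$$

PROOF. Let $S^{(j)}$ be the subgroup fixing $x_1,\dots,x_j$. Let $\ell_j$ be the operator which multiplies each isotypic component for $S^{(j)}$ by its level. These operators commute, and $\ell_j-\ell_{j+1}$ is a projection. Its uniform average over $x_{j+1}$ is central in the group algebra of $S^{(j)}$. So (b) gives, on the level-$r$ space,
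$$\mathbb E[2^{-\ell_{j+1}}\mid\text{past}]\le(1+12r/n)\,2^{-\ell_j}.$$
Let $\Pi_j$ be the spectral projection onto $\ell_j\ge r/2$. Then
$$\mathbb E\|(1-\Pi_J)v\|^2\le2^{-r/2}e^{12rJ/n}\|v\|^2\le e^{-r/5}\|v\|^2.$$

Let $\mathcal A_j$ be the product of those factors whose three indices are at most $j$, and put $v_j=\mathcal A_j\Pi_jv$. The operator $\mathcal A_j$ commutes with $S^{(j)}$, and $\Pi_{j+1}\le\Pi_j$. If the index $j+1$ completes a triple, then $v_{j+1}=\Pi_{j+1}\frac{1+\zeta}2v_j$, where $\zeta=(y\ y'\ x_{j+1})$ and $y,y'$ are earlier points. Otherwise $v_{j+1}=\Pi_{j+1}v_j$. In the first case,
$$\|v_{j+1}\|^2\le\|v_j\|^2-\tfrac14\|(1-\zeta)v_j\|^2.$$
For any three unused points $x$, the cycles $(y\ y'\ x)$ generate a copy of $A_5$. So a 3-cycle on those three points is a word of bounded length in them. By the triangle inequality and (d), the uniform average of $\|(1-\zeta)v_j\|^2$ over $x_{j+1}$ is at least $(cr/n)\|v_j\|^2$. Thus $\mathbb E\|v_J\|^2\le e^{-cr\kappa/n}\|v\|^2$.

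The lemma follows, since $\|\mathcal Av\|^2\le\|v_J\|^2+\|(1-\Pi_J)v\|^2$. □

Densities and norms on $S_n$ refer to the uniform probability measure. For a set $V$ of cards, let $\mathcal P_V$ average a function over right multiplication by the permutations of $V$. Applied to a density, it gives the density of the positions of the cards outside $V$. Let $\mathcal P_{V,j}$ be the projection onto the levels at most $j$ for this action. Put $b=\lceil\log^4n\rceil$.

**PROPOSITION 13.** *Let $F$ be the density of $g_t$ given $\omega$. There is a function $h$, depending on $\omega$ and containing only levels at most $b/2$, such that $\|h\|_2\le C$ and $\mathbb E\|F-h\|_1=o(1)$.*

PROOF. Divide the time into three periods, of lengths $t_1$, $4\lceil C_0\tau\rceil$ and $6n$. Thus $t_1=\frac12\tau\log n+O(\tau)$.

*First period.* Partition the cards uniformly into $b$ blocks $B_i$ of nearly equal size. For each $i$, list the cards outside $B_i$ in uniform order as $x_1,x_2,\dots$. Let $V^j$ be the complement of $\{x_1,\dots,x_{j-1}\}$. Let $p_j$ be the law of $Y_j=g_{t_1}x_j$ given the $V^j$-record, and put $\chi_j^2=|V^j|\,\|p_j\|^2-1$.

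Let $\mathcal G$ be the event that $\sum_j\chi_j^2\le\eta$ for all $b$ lists. By Proposition 10(iii), $\mathbb P(\mathcal G)=1-o(1)$ for a suitable constant $\eta$. Fix a partition and lists for which this holds.

Condition on $\omega$, and for one list put $W=\prod_j|V^j|\,p_j(Y_j)$. Successive conditioning on the records shows that $W/\prod_j(1+\chi_j^2)$ has mean 1. It also shows that $\mathbb E[\varphi(Y)^2/W]\le\|\varphi\|_2^2$ for every $\varphi\ge0$. By Cauchy–Schwarz,
$$\mathbb E[\varphi(Y)\mathbf 1_{\mathcal G}]\le e^{\eta/2}\|\varphi\|_2.$$
So if $F'$ is the conditional subprobability density of $g_{t_1}$ on $\mathcal G$, then $\|\mathcal P_{B_i}F'\|_2^2\le e^\eta$ for all $i$.

On each coset of the permutations of $B_i$, the Fourier coefficients of the nonnegative function $F'$ have operator norm at most its mean on that coset. Plancherel's formula and (c) therefore give $\|\mathcal P_{B_i,j}F'\|_2^2\le2e^\eta n^{2j}$. Let $F'_r$ be the level-$r$ part of $F'$. By (a), each constituent of level $r$ has level at most $r/b$ on some block. If $r\le b/2$, it has level zero on at least half of the blocks. Hence
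$$\|F_r'\|_2^2\le2be^\eta n^{2r/b},\qquad\sum_{r\le b/2}\|F'_r\|_2^2\le4e^\eta.\tag{15}$$

*Second period.* Let $g$ be the permutation made in this period. Take a uniform set $V$ of size $N\ge n/2$, and write its conditional kernel as a product $K'K''$ over the two halves of the period. By Proposition 10(ii), except with probability $O(n^{-19})$, every row of $K'$ is within $1/(2\sqrt N)$ of uniform in $\ell^2$. The same holds for the columns of $K''$ by time reversal, because $gV$ is also uniform and independent of the tosses. By Cauchy–Schwarz, every entry of $K'K''$ is then within $1/(4N)$ of $1/N$.

We apply this to the reversed shuffle. Choose an independent uniform list of distinct positions $y_1,\dots,y_J$, and reveal their backward paths in turn by refining the record. Except with probability $o(1)$, every conditional law of $g^{-1}y_j$ satisfies the hypothesis of Lemma 12. If one does not, we continue the sequence uniformly from that point. This changes it only on an event of probability $o(1)$.

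*Third period.* Select a collision if none of its cards took part in an earlier selected collision of this period. Reveal everything in the period except the outcomes of the selected collisions. These outcomes remain independent and fair. So the conditional average of the permutation made in this period has the form $\pi\prod_i(1+\zeta_i)/2$, where $\pi$ is a known permutation and the $\zeta_i$ are known disjoint 3-cycles.

With probability $1-o(1)$ there are at least $n$ collisions, of which at least $n/(3D)$ are selected. By Chebyshev's inequality, at least $cn/D$ of the selected triples then lie in $\{y_1,\dots,y_J\}$, again with probability $1-o(1)$.

Now condition on $\omega$, on the tosses of the second period, and on what was revealed in the third. The density of $g_t$ on $\mathcal G$ is $\pi g\mathcal AF'$, where the action is by left translation and $\mathcal A=\prod_i(1+g^{-1}\zeta_ig)/2$. Its part of level at most $b/2$ has bounded norm, by (15). The factors of $\mathcal A$ are commuting contractions, so Lemma 12 applies after we discard the triples outside $\{y_1,\dots,y_J\}$. Off an event of probability $o(1)$, the higher levels therefore have expected squared norm at most
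$$\sum_{r>b/2}4be^\eta n^{2r/b}e^{-cr/\log^2n}=o(1).$$
Let $h$ be the conditional expectation, given $\omega$, of the part of level at most $b/2$. □

PROOF OF THEOREM 4. Since $d$ is nonincreasing, and changing $t$ by 1 changes the Gaussian expression by $o(1)$, we may take $t$ even.

Let $V$ be a uniformly chosen block of a uniform partition into $b'=\lceil\log^6n\rceil$ nearly equal blocks. By (a), each constituent of $h$ has nonzero level on at most $b/2$ blocks. So $\mathbb E\|h-\mathcal P_{V,0}h\|_2^2\le Cb/b'=o(1)$. The operator $\mathcal P_{V,0}$ averages over the even permutations of $V$, and so contracts $L^1$. Let $\iota=\operatorname{sgn}g_t$, which $\omega$ determines. Then $\mathcal P_{V,0}F=(1+\iota\operatorname{sgn})\mathcal P_VF$, and Proposition 13 gives
$$\mathbb E\|F-(1+\iota\operatorname{sgn})\mathcal P_VF\|_1=o(1).\tag{16}$$

List the cards outside $V$ in uniform order as $x_1,x_2,\dots$. For $g\in S_n$ put $Y_j=gx_j$, and let $\bar a_j$ be the average of $a_t(x_j,\cdot)$ outside $\{Y_1,\dots,Y_{j-1}\}$. Then
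$$W(g)=\prod_j\big(1+a_t(x_j,Y_j)-\bar a_j\big)$$
is a probability density. Apply the chain rule to the relative entropy of $\mathcal P_VF$ with respect to $W$. By convexity, conditioning the $j$th term further on the record can only increase it. It is then at most $2\,\mathbb E\chi(w_t-z_t)^2$, in the notation of Lemma 11. That lemma and Pinsker's inequality give
$$\mathbb E\|\mathcal P_VF-W\|_1=o(1).\tag{17}$$

Now let $g$ be uniform, so that the lists $(x_j)$ and $(Y_j)$ are independent. For any matrix $B$, the variance of $\sum_xB(x,gx)$ is at most $\sum B(x,y)^2/(n-1)$. Since $\mathbb E\bar a_j^2\le C/(n(n-j+1))$, this bound, applied conditionally on $(Y_j)$, shows that $\sum\bar a_j\to0$ in probability. Also $\sum\bar a_j^2\to0$ in probability. The same variance bound shows that, in probability,
$$\sum_{x\in V}a_t(x,gx)=o(1),\qquad\sum_ja_t(x_j,Y_j)^2=2\sum_{\Lambda^+}\alpha_\lambda^2+o(1).$$
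Expanding the logarithm, we find that $W/\Psi\to1$ in probability, where
$$\Psi(g)=\prod_{\lambda\in\Lambda^+}\exp\big(2\alpha_\lambda\operatorname{Re}(e^{i\phi_t(\lambda)}Z_\lambda(g))-\alpha_\lambda^2\big),\qquad Z_\lambda(g)=\frac1{\sqrt n}\sum_x\tilde f_\lambda(x)\overline{\tilde f_\lambda(gx)}.$$
We have $\|W\|_2^2\le(1+C/n)^n$. A transposition changes $Z_\lambda(g)$ by $O(n^{-1/2})$, so Azuma's inequality gives $\|\Psi\|_2\le C$. Hence $\mathbb E\|W-\Psi\|_1=o(1)$. Together with (16) and (17), this yields
$$\mathbb E\|F-(1+\iota\operatorname{sgn})\Psi\|_1=o(1).$$

It remains to average over $\omega$. If $k$ is odd, reversing the first toss changes the sign of $\iota$ and changes each $\phi_t$ by $o(1)$. So the term containing $\iota$ averages to $o(1)$. If $k$ is even, $1+\iota\operatorname{sgn}$ is the density of $U_t$, and composing with a transposition shows that the $Z_\lambda(g)$ have asymptotically the same joint law on the two cosets. In both cases,
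$$d(t)=\tfrac12\|\mathbb E_\omega\Psi-1\|_1+o(1).$$

Hoeffding's combinatorial central limit theorem [5] says that $\sum_xB(x,gx)$ is asymptotically normal when $B$ has zero row and column sums, its entries are $O(n^{-1/2})$, and the variance has a positive limit. The functions $\tilde f_\lambda/\sqrt n$, $\lambda\in\Lambda_2\setminus0$, are asymptotically orthonormal. Applying the theorem to linear combinations, we see that the $Z_\lambda(g)$, $\lambda\in\Lambda^+$, are asymptotically independent standard complex Gaussians.

As a function of these variables, $\mathbb E_\omega\Psi$ is locally Lipschitz, uniformly in $n$ and $k$, and it is bounded in $L^2$. We may therefore replace them by the Gaussians $Z_\lambda$. Then $\Psi$ is exactly the likelihood ratio of the shift by $(\alpha_\lambda e^{-i\phi_t(\lambda)})_\lambda$. Rotation invariance removes the deterministic part $\theta t$ of $\phi_t$. By the $L^1$ Berry–Esseen bound, $-\sum_{j\le t}\varepsilon_j$ can be coupled with $\sqrt t\,\xi$ with expected error $O(1)$. Since $\mu(\lambda)=o(1)$, the theorem follows. □

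## 6. Open problems.

1. Determine the spectral gap of the whole deck, disregarding the sign representation. The heuristics of Section 1.1 suggest that it is asymptotic to $\min(1/t_{\rm rel},2/\tau)$.
2. For $k=1$, Jiang [6] also finds the profile in chi-square distance. Our proof discards events of small probability and does not give this. Does the chi-square cutoff occur at $\frac12\tau\log n$ for every $k$?
3. If the moved card is chosen from three or more positions, is the cutoff governed by the shortest vector of a lattice of higher rank?
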